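\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mbar}{\overline{\mathcal{M}}_{0,0}(X,e)}

\title{Clemens's inequality in higher dimension and rational surfaces on very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Clemens's genus bound for curves on a very general hypersurface to subvarieties of any dimension $r$ in a very general complete intersection. The bound is sharp, and it takes effect exactly when $r$-planes disappear, which for $r\geq2$ happens far inside the Fano range. We then show that on a very general hypersurface of large degree $d\geq\sqrt{12n}$ in $\P^n$, every parametrization of a rational surface has a base point of multiplicity $\gg d$. Both results hold for subvarieties of arbitrary degree.
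\end{abstract}

\tableofcontents

\section{Introduction}

Much of the birational geometry of a Fano variety is recorded by its spaces of rational curves. If a hypersurface $X\subset\P^n_\C$ of degree $d$ is unirational, then it is covered by rational surfaces, and these give rational curves in the Kontsevich spaces $\Mbar$. One expects a very general Fano hypersurface of large degree not to be unirational, and one would like to see this by showing that such curves are scarce.

This is one reason to study the singularities and the canonical class of $\Mbar$. Starr \cite{St} showed that the singularities are canonical when $X$ is general and $n\geq d+e$, and that the canonical class is often big. Using the circle method, Glas and Hase-Liu \cite{GHL} showed that the open part $\mathcal{M}_{0,0}(X,e)$ is terminal for every smooth $X$, once $n$ is exponentially large in $d$. However, the canonical class only controls rational curves through a general point of the moduli space, and a rational surface need not give such a curve.

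In this paper we prove restrictions that apply to every subvariety of $X$, whatever its degree and however special its position. Let $X\subset\P^n_\C$ be a complete intersection of type $(d_1,\dots,d_c)$, and put
\[
\ep_r=\sum_{i=1}^c\binom{d_i+r}{r}-(r+1)(n-r).
\]
Thus $-\ep_r$ is the expected dimension of the variety of $r$-planes in $X$.

Let $Y\subset X$ be an integral subvariety of dimension $r\geq1$. A \emph{good model} of $Y$ is a projective resolution $Z\to Y$ on which the Gauss map $y\mapsto\mathbb{T}_yY$ becomes a morphism. We write $H$ and $G$ for the pullbacks to $Z$ of the hyperplane class and the Pl\"ucker class. Their intersection numbers do not depend on $Z$. If $g$ is the geometric genus of a general curve section of $Y$, we set
\[
\lambda(Y)=3+\frac{2g-2}{\deg Y}\geq1.
\]
With this normalization, a smooth hypersurface of degree $d$ has $\lambda=d$.

\begin{thm}\label{thm:genus}
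Let $X\subset\P^n_\C$ be a very general complete intersection. Then every integral subvariety $Y\subset X$ of dimension $r\geq1$ satisfies
\begin{equation}\label{eq:gauss}
(G+2H)(G+3H)\cdots(G+(r+1)H)\geq r!\,(\ep_r+r+1)\,H^r.
\end{equation}
In particular,
\begin{equation}\label{eq:lambda}
\binom{\lambda(Y)+r}{r}\geq\ep_r+r+1.
\end{equation}
\end{thm}

For a curve on a hypersurface, \eqref{eq:lambda} is Clemens's inequality $2g-2\geq(d-2n+1)\deg Y$ from \cite{Cl}. For an $r$-plane, \eqref{eq:gauss} says that $\ep_r\leq0$. When all $d_i\geq2$ and $X$ is not a quadric, this is precisely the condition for $r$-planes to exist \cite{DM}. Equality also holds in \eqref{eq:gauss} when $X$ is a hypersurface and $Y=X$.

For hypersurfaces and fixed $r$, the transition therefore occurs at $n\asymp d^r$, as in the Tsen--Lang theorem. When $n=o(d^r)$, the theorem gives $\lambda(Y)\geq(1-o(1))d$, so linear sections asymptotically minimize $\lambda$ among all $r$-dimensional subvarieties.

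The invariant $\lambda$ is unbounded on rational surfaces, so a lower bound for it cannot exclude them. Our second result holds for all values of $\lambda$. If $f$ is a rational map from a smooth surface to $\P^n$, given by sections $f_0,\dots,f_n$ with no common component, let $m(f)$ be the largest order to which all the $f_i$ vanish at a single point.

\begin{thm}\label{thm:base}
Let $X\subset\P^n_\C$ be a very general hypersurface of degree $d\geq10^5$, with $d^2\geq12n$. Let $\Sigma$ be $\P^2$ or a Hirzebruch surface. Then every rational map $f\colon\Sigma\dashrightarrow X$ with two-dimensional image satisfies $m(f)>10^{-5}d$.
\end{thm}

We have not tried to optimize the constants. The number $12$ cannot be lowered below $6$, since $X$ contains planes when $\ep_2\leq0$. For $1\leq j\leq e/2$, let $\Delta_j\subset\Mbar$ be the locus of stable maps with a node that separates the source into parts of degrees $j$ and $e-j$.

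\begin{cor}\label{cor:moduli}
Let $X$ be as in Theorem~\ref{thm:base}.
\begin{enumerate}
\item Let $e\geq1$, and consider a family of stable maps $\P^1\to\Mbar$ whose general member has smooth source. If the family sweeps out a surface, then it meets $\Delta_j$ for some $j>10^{-5}d$.
\item If $\P^N\dashrightarrow X$ is a unirational parametrization given by coprime forms, then these forms all vanish to order greater than $10^{-5}d$ along some subvariety of codimension two.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:genus} by itself already excludes many familiar varieties.

\begin{cor}\label{cor:special}
Let $X$ be as in Theorem~\ref{thm:genus}. Let $V\to X$ be a morphism from a smooth projective $r$-fold that is generically finite onto its image, and let $H$ be the pullback of the hyperplane class.
\begin{enumerate}
\item If $\ep_r>\binom{2r+2}{r}-r-1$, then $K_V\cdot H^{r-1}>0$. In particular, $V$ is not abelian, Calabi--Yau, Fano or toric.
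\item If $V$ is a surface that is not of general type, then $11(K_V+H)\cdot H\geq2(\ep_2-11)H^2$.
\end{enumerate}
\end{cor}

For example, a very general sextic in $\P^7$ is Fano, but it receives no generically finite morphism from an abelian, K3 or del Pezzo surface.

Ein \cite{Ein} and Voisin \cite{Vo} extended Clemens's method to subvarieties of higher dimension. For fixed $r$ their bounds require $d$ to be about $2n$. In the Fano range, Beheshti and Starr \cite{BS} restricted the rational surfaces that can sweep out a hypersurface of index one.

The work closest to ours is that of Beheshti and Riedl \cite{BR}, who treat very general hypersurfaces with $n$ large and $d$ at least a suitable fixed proportion of $n$. They exclude surfaces in a given family, and surfaces with $K\cdot H/H^2$ bounded. They deduce that a family as in Corollary~\ref{cor:moduli}(i) must meet the boundary. Our results apply when $d\asymp\sqrt n$, and Theorem~\ref{thm:base} needs no bound on $K\cdot H/H^2$. See also \cite{DJR} for a recent restriction on rational surfaces in conic bundles, and \cite{HL,Mi} for recent work with the circle method in the opposite range, where $n$ is large and morphisms to $X$ are plentiful.

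We stress that we do not prove that any Fano hypersurface fails to be unirational. Parametrizations with base points of multiplicity greater than $10^{-5}d$ are not excluded by our arguments.

\subsection*{Outline}

Following Clemens, Ein and Voisin, we begin with the fact that a subvariety of a very general $X$ follows every first-order deformation of $X$. This gives a fixed finite number of sections of its normal sheaf, which are too few to matter when $\deg Y$ is large. We amplify them by reducing modulo $p$, pulling back by Frobenius, and multiplying by the sections of a suitable vector bundle. The outcome is the following statement.

\begin{prop}\label{prop:count}
Let $Z$ be a smooth projective $r$-fold over an algebraically closed field. Let $\pi\colon Z\to\P^r$ be a surjective morphism, let $H=\pi^*\O(1)$, and let $M$ be a globally generated line bundle. Let $N$ be a vector bundle on $Z$ which, outside a closed set of codimension at least two, is an extension
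\begin{equation}\label{eq:ext}
0\to H^{\oplus b}\to N\to M\to0.
\end{equation}
Suppose that there is a map $\beta\colon N\to\bigoplus_{i=1}^cH^{d_i}$ whose image on global sections contains $\bigoplus_i\pi^*H^0(\P^r,\O(d_i))$. Then
\[
\prod_{j=1}^r(M+jH)\geq r!\left(\sum_{i=1}^c\binom{d_i+r}{r}-(r+1)b\right)H^r.
\]
\end{prop}

The bundles that we use are the supernatural bundles of Eisenbud and Schreyer \cite{ES}. The idea of combining them with Frobenius, as an asymptotic substitute for Ulrich sheaves, is due to Ma \cite{Ma}; see also \cite{IMW}.

For Theorem~\ref{thm:base}, let $\Sigma$ be $\P^2$ or a Hirzebruch surface, and let $f\colon\Sigma\dashrightarrow\P^n$ have two-dimensional image. Suppose that $f$ is given by sections of $L$ with no common component. Resolve $f$ by a sequence of blow-ups $S\to\Sigma$ at base points, and write $H=L-\sum m_iE_i$, where the $E_i$ are the total exceptional divisors. Then $1\leq m_i\leq m(f)$. Put $k=H^2$, and let $g$ be the genus of the preimage in $S$ of a general hyperplane. We have
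\begin{equation}\label{eq:noether}
L^2=k+\sum m_i^2,\qquad \eta:=2g-2-K_\Sigma\cdot L=k+\sum m_i.
\end{equation}
Finally, put $s=\lceil10L^2/\eta\rceil$. It follows from \eqref{eq:noether} that
\begin{equation}\label{eq:s}
10\leq s\leq 11L^2/\eta\qquad\text{and}\qquad s\leq10\max\{1,m(f)\}.
\end{equation}

\begin{prop}\label{prop:curve}
Suppose that the image of $f$ lies in a hypersurface $X$ of degree $d$, and that $300\,dsk\leq\eta$. If $\Sigma$ is a Hirzebruch surface, suppose also that $L$ has degree at least $s$ on the fibers of the ruling. Let $K=\C(\Sigma)$. Then the point $f\in X(K)$ lies on a geometrically integral curve in $X_K$ of degree at most $30s$.
\end{prop}

Here $X$ is arbitrary. The proposition is in the spirit of Halphen's principle that a variety of large genus lies on a larger variety of small degree, and we prove it with auxiliary polynomials as in Thue's method. We then apply Theorem~\ref{thm:genus} twice. The first application shows that $\eta/k$ is large, so that Proposition~\ref{prop:curve} applies whenever $m(f)$ is small. The second shows that curves of small degree on $X$ cannot move in a family with rational base.

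\section{Preliminaries}

\subsection{Reduction to first-order deformations}

Let $\mathcal{B}=\bigoplus_iH^0(\P^n,\O(d_i))$, and let $X$ be defined by $F=(F_1,\dots,F_c)\in\mathcal{B}$. Let $Z$ be a good model of an $r$-dimensional subvariety $Y\subset X$. The Gauss map gives an exact sequence of vector bundles
\[
0\to\mathcal{T}\to\O_Z^{\oplus(n+1)}\to Q\to0,
\]
where the general fiber of $\mathcal{T}$ is the affine tangent space of $Y$. The bundle $Q$ has rank $n-r$ and determinant $G$. Put $N=Q\otimes H$. The gradients of the $F_i$ annihilate $\mathcal{T}$, so they define a map $\beta\colon N\to\bigoplus_iH^{d_i}$.

\begin{lem}\label{lem:vary}
Let $F\in\mathcal{B}$ be very general. Then every integral $Y\subset X$ of positive dimension has a good model on which the image of $H^0(\beta)$ contains the pullback of every element of $\mathcal{B}$.
\end{lem}

\begin{proof}
The pairs $(F,Y)$ with $Y\subset V(F)$ integral are parametrized by countably many varieties over $\mathcal{B}$. Apply resolution of singularities over their generic points, generic smoothness, and Noetherian induction. We may then assume that each such variety $T$ has two properties. First, there is a smooth projective family $\mathcal{Z}\to T$ with a map to $\P^n$, whose fibers are good models of the corresponding $Y$. Second, $T\to\mathcal{B}$ is either smooth or not dominant. Take $F$ outside the images of the non-dominant $T$.

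Let $Z$ be the fiber of $\mathcal{Z}$ at a point $(F,Y)$, and let $P\in\mathcal{B}$. By smoothness, the map $x=(x_0,\dots,x_n)\colon Z\to\P^n$ has a first-order deformation whose image lies in $V(F-\epsilon P)$. On a small affine open set $U\subset Z$, we can trivialize the deformations of $Z$ and $H$. The deformed map then becomes $x+\epsilon v_U$, with $v_U\in H^0(U,H)^{n+1}$.

Changing the trivializations adds to $v_U$ a combination of $x$ and its first derivatives, and such a combination maps to zero in $N$. Hence the $v_U$ glue to a section $\nu\in H^0(Z,N)$. The equations $(F_i-\epsilon P_i)(x+\epsilon v_U)=0$ say that $\beta(\nu)=P(x)$.
\end{proof}

\subsection{Properties of the Gauss class}

\begin{lem}\label{lem:gauss}
Let $Z$ be a good model of an $r$-dimensional subvariety $Y$.
\begin{enumerate}
\item The class $K_Z+(r+1)H-G$ is effective.
\item We have $G^iH^{r-i}\leq(\lambda(Y)-1)^iH^r$ for $0\leq i\leq r$.
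\item If $V$ is smooth and projective, and $V\to Y$ is surjective and generically finite, then
\[
\lambda(Y)\leq3+\frac{(K_V+(r-1)H)\cdot H^{r-1}}{H^r},
\]
where the intersection numbers are taken on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
In local coordinates, consider the matrix with rows $x,\partial_1x,\dots,\partial_rx$. Its maximal minors glue to sections of $K_Z+(r+1)H$ that define the Gauss map. Thus $G$ is the moving part of the linear system they span, which proves (i).

Since $H$ is nef, (i) and adjunction give $GH^{r-1}\leq2g-2+2H^r=(\lambda(Y)-1)H^r$. Part (ii) follows from the Khovanskii--Teissier inequalities for the nef classes $G$ and $H$ \cite[\S1.6]{Laz}. Part (iii) is the Riemann--Hurwitz formula, applied to a general curve section of $Y$ and its preimage in $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}, assuming Proposition~\ref{prop:count}]
Take $Z$ as in Lemma~\ref{lem:vary}, and let $\pi\colon Z\to\P^r$ be a general linear projection. Since $Q$ is globally generated of rank $n-r$, a general choice of $n-r-1$ sections is linearly independent outside codimension two. There the quotient of $Q$ by these sections is $\det Q$. This gives \eqref{eq:ext} with $b=n-r-1$ and $M=G+H$, and Proposition~\ref{prop:count} yields \eqref{eq:gauss}.

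By Lemma~\ref{lem:gauss}(ii), the left-hand side of \eqref{eq:gauss} is at most $H^r\prod_{j=1}^r(\lambda(Y)+j)$. This gives \eqref{eq:lambda}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
Let $Y$ be the image of $V$. If $K_VH^{r-1}\leq0$, then $\lambda(Y)\leq r+2$ by Lemma~\ref{lem:gauss}(iii). So (i) follows from \eqref{eq:lambda}.

In (ii), a good model $Z$ of $Y$ is not of general type. By Lemma~\ref{lem:gauss}(i), the class $G-3H$ is not big. Siu's criterion \cite[Theorem 2.2.15]{Laz} says that a difference $D-D'$ of nef classes on a surface is big if $D^2>2DD'$. Hence $G^2\leq6GH$, and \eqref{eq:gauss} gives
\[
2(\ep_2+3)H^2\leq G^2+5GH+6H^2\leq\bigl(11(\lambda(Y)-1)+6\bigr)H^2
\]
on $Z$. Thus $11(\lambda(Y)-3)\geq2(\ep_2-11)$, and we conclude by Lemma~\ref{lem:gauss}(iii).
\end{proof}

\subsection{Spreading out}\label{sec:spread}

It is enough to prove Proposition~\ref{prop:count} in positive characteristic. Indeed, the hypothesis on $\beta$ is witnessed by finitely many sections of $N$, one for each $i$ and each monomial of degree $d_i$ on $\P^r$. In characteristic zero, these sections and all the other data are defined over a finitely generated subring of the ground field. After inverting one element of this ring, the hypotheses hold on every geometric fiber, and the intersection numbers are constant. We may then pass to the fiber over a closed point.

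\section{Counting sections in positive characteristic}

In this section we prove Proposition~\ref{prop:count} in characteristic $p>0$. The parameter $q$ runs through the powers of $p$, and implied constants may depend on everything except $q$.

\subsection{The auxiliary bundles}

Let $\sigma\colon(\P^1)^r\to\P^r$ be the quotient by the symmetric group. It is finite and flat, and $\sigma^*\O(1)=\O(1,\dots,1)$. Define vector bundles
\[
E_q=\sigma_*\O(q,2q,\dots,rq)\ \text{ on }\P^r,\qquad \mathcal{E}_j=\pi^*E_q\otimes H^{jq}\ \text{ on }Z.
\]

\begin{lem}\label{lem:asymp}
\leavevmode
\begin{enumerate}
\item Let $D$ be a globally generated line bundle on $Z$. Then $h^i(\pi^*E_q\otimes D^q)=O(q^{r-1})$ for $i>0$, and
\[
h^0(\pi^*E_q\otimes D^q)=q^r\prod_{j=1}^r(D+jH)+O(q^{r-1}).
\]
\item If $-r\leq j\leq-1$, then $h^i(\mathcal{E}_j)=O(q^{r-1})$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
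(i) The scheme $Z'=Z\times_{\P^r}(\P^1)^r$ is finite over $Z$. The bundle $\pi^*E_q\otimes D^q$ is the direct image of the $q$th power of a fixed globally generated line bundle on $Z'$. Let $\psi$ be the morphism defined by this line bundle. For large $q$, the $i$th cohomology group in question is $H^0(R^i\psi_*\O_{Z'}(q))$. If $i>0$, then $R^i\psi_*\O_{Z'}$ is supported where $\psi$ has positive-dimensional fibers, and this locus has dimension less than $r$. This proves the first assertion.

It remains to compute the Euler characteristic. We have $\chi(E_q(t))=\prod_{j=1}^r(t+jq+1)$. Let $h$ be the hyperplane class of $\P^r$, and let $e_i$ be the $i$th elementary symmetric function of $1,\dots,r$. Comparing the coefficients of $t^r,t^{r-1},\dots$ in the Riemann--Roch formula gives
\[
\operatorname{ch}_i(E_q)=\bigl((r-i)!\,e_iq^i+O(q^{i-1})\bigr)h^i.
\]
Riemann--Roch on $Z$ now gives $\chi(\pi^*E_q\otimes D^q)=q^r\sum_ie_iH^iD^{r-i}+O(q^{r-1})$, as required.

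(ii) Fix an integer $t$. The cohomology of $E_q(jq+t)$ is that of
\[
\O\bigl((1+j)q+t,\dots,(r+j)q+t\bigr)
\]
on $(\P^1)^r$. One of these degrees is independent of $q$, so the K\"unneth formula gives $h^i(E_q(jq+t))=O(q^{r-1})$. Every coherent sheaf $\mathcal{F}$ on $\P^r$ has a finite resolution by sums of line bundles, so the same bound holds for $h^i(\mathcal{F}\otimes E_q(jq))$. Apply this to the sheaves $R^a\pi_*\O_Z$ and use the Leray spectral sequence.
\end{proof}

Put $W_j=H^0(Z,\mathcal{E}_j)$. For fixed $j\geq0$, the lemma gives
\begin{equation}\label{eq:W}
\dim W_j=r!\binom{j+r}{r}(H^r)\,q^r+O(q^{r-1}).
\end{equation}
Let $x_0,\dots,x_r$ be the sections of $H$ that define $\pi$.

\begin{lem}\label{lem:generate}
Fix $d\geq1$. The products $P^qw$, where $P$ is a monomial of degree $d$ in $x_0,\dots,x_r$ and $w\in W_0$, span a subspace of codimension $O(q^{r-1})$ in $W_d$.
\end{lem}

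\begin{proof}
The sections $x_0^q,\dots,x_r^q$ have no common zero. For $j\geq1$, their Koszul complex is therefore an exact sequence
\[
0\to\mathcal{E}_{j-r-1}\to\cdots\to\mathcal{E}_{j-2}^{\oplus\binom{r+1}{2}}\to\mathcal{E}_{j-1}^{\oplus(r+1)}\to\mathcal{E}_j\to0.
\]
So the cokernel of $W_{j-1}^{\oplus(r+1)}\to W_j$ has dimension at most $\sum_{i=1}^r\binom{r+1}{i+1}h^i(\mathcal{E}_{j-i-1})$. Since $j-i-1\geq-r$, this is $O(q^{r-1})$ by Lemma~\ref{lem:asymp}. Apply this for $j=1,\dots,d$.
\end{proof}

\subsection{Pulling back by Frobenius}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
By Section~\ref{sec:spread}, we may work in characteristic $p$. A superscript $(q)$ denotes pullback by the $q$th power absolute Frobenius of $Z$. The map $\beta^{(q)}$ induces a linear map
\begin{equation}\label{eq:frob}
H^0(Z,N^{(q)}\otimes\pi^*E_q)\to\bigoplus_{i=1}^cW_{d_i}.
\end{equation}
Let $P$ be a monomial of degree $d_i$. By hypothesis, some $\nu\in H^0(Z,N)$ has $\beta(\nu)=(0,\dots,P,\dots,0)$. For $w\in W_0$, the map \eqref{eq:frob} sends $\nu^{(q)}\otimes w$ to $(0,\dots,P^qw,\dots,0)$. By Lemma~\ref{lem:generate}, the cokernel of \eqref{eq:frob} has dimension $O(q^{r-1})$.

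Outside codimension two, $N^{(q)}$ is an extension of $M^q$ by $(H^q)^{\oplus b}$. Sections of vector bundles on $Z$ extend across closed sets of codimension two. Hence the source of \eqref{eq:frob} has dimension at most $b\dim W_1+h^0(\pi^*E_q\otimes M^q)$, and so
\[
\sum_{i=1}^c\dim W_{d_i}\leq b\dim W_1+h^0(\pi^*E_q\otimes M^q)+O(q^{r-1}).
\]
Insert \eqref{eq:W} and Lemma~\ref{lem:asymp}(i), divide by $q^r$, and let $q\to\infty$.
\end{proof}

\section{Auxiliary polynomials}

We return to the complex numbers and prove Proposition~\ref{prop:curve}, keeping its notation and hypotheses. Choose general coordinates on $\P^n$, and put $y_i=f_i/f_0\in K$ and $t=y_1$. Then $f_0$ and $f_1$ have no common component. By Bertini's theorem, a general member of the pencil $t=\text{const}$ on $S$ is a smooth connected curve of genus $g$. Let $R_e\subset K$ be the set of values at $(y_1,\dots,y_n)$ of complex polynomials of degree at most $e$.

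A \emph{relation} for $z_1,\dots,z_l\in R_d$ is a non-zero element
\[
\Phi\in H^0(\Sigma,A)\otimes\C[T,Z_1,\dots,Z_l],
\]
where $A$ is a line bundle on $\Sigma$, such that $\Phi(t,z_1,\dots,z_l)=0$ as a rational section of $A$. Its \emph{weight} is
\[
w(\Phi)=A\cdot L+dk\sum_{i=1}^l\deg_{Z_i}\Phi.
\]
Both terms are non-negative, since $L$ is nef and $A$ is effective.

A relation $\Phi(T,Z)$ for a single element $z$ is \emph{small} if it defines a prime divisor on $\Sigma\times\A^2$ and satisfies
\[
\partial_Z\Phi(t,z)\neq0\qquad\text{and}\qquad w(\Phi)\leq\eta/5.
\]
By Hensel's lemma, $\Phi$ then has a unique root $\widehat z\in K[[T-t]]$ with constant term $z$. We will show that $z\mapsto\widehat z$ is well defined on $R_d$ and respects sums and products. It will follow that $(\widehat y_1,\dots,\widehat y_n)$ is a branch of a curve in $X_K$.

\subsection{Existence of small relations}

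\begin{lem}\label{lem:A}
There is a globally generated line bundle $A$ on $\Sigma$ such that $L-sA$ is nef and $h^0(A)\geq L^2/(4s^2)$.
\end{lem}

\begin{proof}
If $\Sigma=\P^2$ and $L=\O(\delta)$, take $A=\O(\lfloor\delta/s\rfloor)$. Otherwise, the nef cone is spanned by the fiber class $\varphi$ and a section class $\xi$ with $\xi^2=a\geq0$. Write $L=l\xi+l'\varphi$, so that $L^2=al^2+2ll'$. Take $A=\alpha\xi+\alpha'\varphi$, with $\alpha=\lfloor l/s\rfloor$ and $\alpha'=\lfloor l'/s\rfloor$. We have assumed that $l\geq s$, so $\alpha\geq1$ and
\[
h^0(A)=\frac{a\alpha(\alpha+1)}{2}+(\alpha+1)(\alpha'+1)\geq\frac{al^2}{4s^2}+\frac{ll'}{s^2}\geq\frac{L^2}{4s^2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:exist}
Let $1\leq e\leq d$. Every $z\in R_e$ has a small relation involving only monomials $T^iZ^j$ with $i+ej\leq30es$.
\end{lem}

\begin{proof}
Take $A$ from Lemma~\ref{lem:A}. There are more than $450es^2$ such monomials. Their combinations with coefficients in $H^0(\Sigma,A)$ therefore form a space of dimension greater than $112eL^2$.

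The rule $\Phi\mapsto f_0^{30es}\Phi(t,z)$ maps this space linearly to $H^0(S,D)$, where $D=A+30esH$. The class $D$ is big and globally generated, and a nondegenerate surface in $\P^N$ has degree at least $N-1$. Hence $h^0(D)\leq D^2+2$. We have $A^2\leq L^2/s^2$ and $A\cdot H=A\cdot L\leq L^2/s$. Moreover, \eqref{eq:s} and the hypothesis $300dsk\leq\eta$ give $es^2k\leq11L^2/300$. Thus
\[
h^0(D)\leq L^2/s^2+60eL^2+900e^2s^2k+2\leq96eL^2,
\]
so $z$ has a relation with coefficients in $H^0(\Sigma,A)$.

Now consider all relations for $z$ that use only the allowed monomials and whose line bundle $A'$ satisfies $A'\cdot L\leq L^2/s$. Choose one, say $\Phi$, of least degree in $Z$. Since $\operatorname{Pic}(\Sigma\times\A^2)=\operatorname{Pic}\Sigma$, the prime factors of $\Phi$ have the same shape and satisfy the same bounds. One of them is a relation, so we may assume that $\Phi$ is prime.

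If $\Phi$ did not involve $Z$, then its divisor would be $f_0T=f_1$. This would force $A'=L$, contradicting $A'\cdot L\leq L^2/s$. So $\partial_Z\Phi$ is non-zero, and by minimality it does not vanish at $(t,z)$. Finally,
\[
w(\Phi)\leq L^2/s+30sdk\leq\eta/10+\eta/10.\qedhere
\]
\end{proof}

\subsection{Rigidity of small relations}

\begin{lem}\label{lem:rigid}
Let $\Phi_1,\Phi_2$ be small relations for $z_1,z_2\in R_d$, with roots $\widehat z_1,\widehat z_2$. Let $\Psi$ be a relation for the pair $(z_1,z_2)$ with $w(\Psi)\leq2\eta/5$. Then $\Psi(T,\widehat z_1,\widehat z_2)=0$.
\end{lem}

\begin{proof}
Suppose instead that this power series has finite order $\ell$. Since $\Psi$ is a relation, $\ell\geq1$.

Let $\Pi=\Sigma\times\P^1\times\P^1$, with affine coordinates $Z_1,Z_2$ on the last two factors. After homogenization, $\Phi_1(T,Z_1)$ and $\Phi_2(T,Z_2)$ define two distinct prime divisors in $\Pi\times\A^1$. Let $\mathcal{W}$ be their intersection. It contains the graph of the rational map $(z_1,z_2,t)$ on $\Sigma$. Near the generic point of this graph, $\mathcal{W}$ is \'etale over $\Sigma\times\A^1$. Its completed local ring there is $K[[T-t]]$, with $Z_i=\widehat z_i$. So $\Psi$ is a unit times $(T-t)^\ell$ near that point.

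Let $W\subset\Pi$ be the fiber of $\mathcal{W}$ over a general value $T=\tau$. It is a complete intersection surface, and so it is Gorenstein. It contains the image $\Gamma$ of the curve $t=\tau$ on $S$. The curve $\Gamma$ has geometric genus $g$, and it projects birationally onto a curve of class $L$ in $\Sigma$. At the generic point of $\Gamma$, the surface $W$ is smooth and $\Psi$ vanishes to order $\ell$.

Each $z_i$ has degree at most $dk$ on $\Gamma$. Hence the line bundle on $\Pi$ attached to a relation has degree on $\Gamma$ at most the weight of that relation. By adjunction,
\begin{equation}\label{eq:KW}
K_W\cdot\Gamma\leq K_\Sigma\cdot L+w(\Phi_1)+w(\Phi_2).
\end{equation}

Let $W'$ be the minimal resolution of the normalization of the component of $W$ that contains $\Gamma$. Let $\rho\colon W'\to W$ be the natural map, and let $\Gamma'$ be the strict transform of $\Gamma$. Write $K_{W'}=\rho^*K_W-\Delta$, where $\Delta$ is supported where $\rho$ is not a local isomorphism. In particular, $\Gamma'$ is not a component of $\Delta$. The pushforward of $\Delta$ to the normalization is the conductor divisor, which is effective by duality for finite maps. Since $K_{W'}$ is nef over the normalization, the negativity lemma \cite[Lemma 3.39]{KM} shows that $\Delta$ is effective. Thus $K_{W'}\cdot\Gamma'\leq K_W\cdot\Gamma$.

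The divisor of $\rho^*\Psi$ is $\ell\Gamma'$ plus an effective divisor not containing $\Gamma'$. So $\ell\,\Gamma'^2\leq w(\Psi)$, and therefore $\Gamma'^2\leq w(\Psi)$. Together with \eqref{eq:KW}, this gives
\[
2g-2\leq K_{W'}\cdot\Gamma'+\Gamma'^2\leq K_\Sigma\cdot L+w(\Phi_1)+w(\Phi_2)+w(\Psi).
\]
In other words, $\eta\leq4\eta/5$. This is impossible, since $\eta\geq k>0$.
\end{proof}

\subsection{Construction of the curve}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
By Lemma~\ref{lem:exist}, every $z\in R_d$ has a small relation. The series $\widehat z$ does not depend on which one we choose. To see this, apply Lemma~\ref{lem:rigid} to $\Psi=Z_1-Z_2$, which has weight $2dk\leq2\eta/5$. The small relations $Z-a$ and $Z-T$ show that $\widehat a=a$ for $a\in\C$, and that $\widehat t=T$.

Suppose that $z_1$, $z_2$ and $z_1z_2$ lie in $R_d$, and let $\Phi$ be a small relation for $z_1z_2$. Then $\Phi(T,Z_1Z_2)$ is a relation for $(z_1,z_2)$ of weight at most $2w(\Phi)$. By Lemma~\ref{lem:rigid}, the series $\widehat z_1\widehat z_2$ is a root of $\Phi$. Its constant term is $z_1z_2$, so it equals $\widehat{z_1z_2}$. The same argument with $\Phi(T,Z_1+Z_2)$ shows that $z\mapsto\widehat z$ is additive.

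Let $F$ be the equation of $X$. Every monomial of degree at most $d$ in the $y_i$ lies in $R_d$, and $F(1,y_1,\dots,y_n)=0$. It follows that
\[
F(1,\widehat y_1,\dots,\widehat y_n)=0\quad\text{in }K[[T-t]].
\]
Let $C\subset X_K$ be the Zariski closure of this formal arc. It contains the point $f$. We have $\widehat y_1=T$, and each $\widehat y_i$ is algebraic over $K(T)$, so $C$ is an integral curve. Its function field embeds in $K((T-t))$, so it is geometrically integral.

Finally, let $u$ be a general linear form on $\P^n$ with complex coefficients. Then $(x_0:x_1:u)$ has no base point on $C$, and it is birational onto its image by the primitive element theorem. The image is therefore a plane curve of degree $\deg C$. It is parametrized by $(1:T:\widehat z)$, where $z=u(1,y_1,\dots,y_n)\in R_1$. Lemma~\ref{lem:exist} with $e=1$ now gives $\deg C\leq30s$.
\end{proof}

\section{Putting everything together}

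In this section $X$ is a very general hypersurface with $d\geq10^5$ and $d^2\geq12n$. Then
\begin{equation}\label{eq:eps}
2(\ep_2-11)=(d+1)(d+2)-6n-10\geq d^2/2.
\end{equation}

\subsection{Rational surfaces}

\begin{lem}\label{lem:pencil}
Let $V\subset\P^1\times X$ be an integral surface that dominates $\P^1$ and whose image $Y\subset X$ is a surface. Then the general fiber of $V\to\P^1$ has degree $b>d/3$.
\end{lem}

\begin{proof}
Let $\Gamma\subset V$ be the preimage of a general hyperplane. It is an integral curve of degree $b$ over $\P^1$. Put $k'=H\cdot\Gamma$. A general linear projection $\P^n\dashrightarrow\P^1$ separates the $b$ points of a general fiber, so it maps $\Gamma$ birationally onto a curve of bidegree $(b,k')$ in $\P^1\times\P^1$. The geometric genus of $\Gamma$ is therefore at most $(b-1)(k'-1)$.

Applying Lemma~\ref{lem:gauss}(iii) to a resolution of $V$, we obtain $\lambda(Y)<2b+1$. By \eqref{eq:lambda} and \eqref{eq:eps},
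\[
(2b+3)^2>(\lambda(Y)+1)(\lambda(Y)+2)\geq2(\ep_2+3)>d^2/2.
\]
Since $d\geq10^5$, this gives $b>d/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Suppose that $m(f)\leq10^{-5}d$. By \eqref{eq:s}, we have $s\leq10^{-4}d$.

The class $-K_\Sigma$ is effective and $L$ is nef, so $\eta\geq2g-2=(K_S+H)\cdot H$. Since $S$ is rational, Corollary~\ref{cor:special}(ii) and \eqref{eq:eps} give
\[
\eta\geq d^2k/22\geq300\,dsk.
\]
If $\Sigma$ is a Hirzebruch surface, apply Lemma~\ref{lem:pencil} to the closure of its image in $\P^1\times X$. This shows that $L$ has degree greater than $d/3\geq s$ on the fibers.

Proposition~\ref{prop:curve} therefore applies. Spreading out the curve that it provides, we obtain an open set $U\subset\A^2\subset\Sigma$ and a flat family of integral curves $C_u\subset X$, for $u\in U$, with
\[
f(u)\in C_u\qquad\text{and}\qquad\deg C_u\leq30s<d/3.
\]
The image of $f$ is a surface, so there are points $u,u'\in U$ with $C_u\neq C_{u'}$. The restriction of the family to the line through $u$ and $u'$ then sweeps out a surface. Its closure in $\P^1\times X$ contradicts Lemma~\ref{lem:pencil}.
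\end{proof}

\subsection{Kontsevich spaces and parametrizations}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
(i) Let $S_0\to\P^1$ be the minimal resolution of the total space of the family. Its fibers are reduced trees of smooth rational curves. In each fiber, choose a component such that every branch attached to it has degree at most $e/2$. Such a component exists in any weighted tree.

A leaf of a reducible reduced fiber is a $(-1)$-curve. By contracting leaves repeatedly, we can contract all the components that were not chosen. We obtain a Hirzebruch surface $\Sigma$ and a rational map $f\colon\Sigma\dashrightarrow X$.

Suppose that a branch is contracted to $z\in\Sigma$. Since the fibers of $S_0$ are reduced, the branch is the total transform of the exceptional curve of the blow-up at $z$. Its degree is therefore the multiplicity of $z$ as a base point of $f$. By Theorem~\ref{thm:base}, some branch has degree $j$ with $10^{-5}d<j\leq e/2$. The corresponding stable map lies in $\Delta_j$.

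(ii) A general plane in $\P^N$ has two-dimensional image in $X$. It meets the base locus only at general points of components of codimension two, and restricting to the plane preserves the order of vanishing of the forms at these points. Apply Theorem~\ref{thm:base} to this restriction.
\end{proof}

\begin{rem}
The bound in Lemma~\ref{lem:pencil} has the correct order, because $X$ contains pencils of plane curves of degree $d$. This is why the proof stops at multiplicities of order $d$. Excluding all rational surfaces, and hence proving non-unirationality, would require a further idea for base points of higher multiplicity.
\end{rem}

\end{document}
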